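\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}

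\begin{document}

\title[The fastest particle and fast dynamo action]{The fastest particle and fast dynamo action:\\ a criterion and the Bayly--Childress flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the kinematic dynamo equation on $\T^2\times\R$ for time-periodic velocity fields that do not depend on the vertical coordinate. We prove a criterion for fast dynamo action that involves no small or large parameter. It asks that the particle which rises fastest be hyperbolic, and that the homoclinic orbits which fall least behind it be transverse and have the same orientation. The rest of the flow may contain elliptic islands and homoclinic tangencies. We verify the criterion by hand for the pulsed Beltrami waves of Bayly and Childress, at amplitude $\pi$ and at every amplitude at least $7$. These flows are therefore fast dynamos. The proof finds an unstable eigenvalue at a complex vertical wavenumber, where the dynamics concentrates on a few orbits, and returns to real wavenumbers by subharmonicity.
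\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A weak magnetic field $B$, carried by an incompressible fluid with velocity $u$ and resistivity $\eps>0$, obeys
\begin{equation}\label{eq:dynamo}
\partial_tB+(u\cdot\nabla)B-(B\cdot\nabla)u=\eps\Delta B,\qquad \operatorname{div}B=0 .
\end{equation}
Let $\gamma_\eps$ be the supremum of the exponential growth rates of its finite-energy solutions. The flow is a \emph{dynamo} if $\gamma_\eps>0$. A dynamo is \emph{slow} if $\gamma_\eps\to0$ as $\eps\to0$, and \emph{fast} if $\liminf_{\eps\to0}\gamma_\eps>0$. Only fast dynamos can amplify a field on the time scale of the flow when $\eps$ is as small as it is in stars. We refer to \cite{CG} for background.

Navarro-Fern\'andez and Villringer \cite{NV} proved that a large class of smooth helical flows are dynamos, with a mode growing at rate $\eps^{1/3}$. These flows cannot be fast, because a smooth fast dynamo must have chaotic trajectories \cite{Vishik,KY}. Fast dynamos in flat space have been constructed only recently. There are Lipschitz examples on $\R^3$ \cite{CZSV25} and on $\T^3$ \cite{CZSV26,Niebel}, and a smooth random example \cite{Rowan}. Coti Zelati, Sorella and Villringer \cite{CZSVsmooth} then found an open family of smooth autonomous examples on $\T^3$, which settles the conjecture of Zeldovich and Sakharov.

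These examples are designed for their proofs. They rely on rescaling, on randomness, or on a stretching parameter that is taken sufficiently large. It remains a problem to decide whether a \emph{given} flow is a fast dynamo. This includes the flows behind the classical numerical evidence \cite{BC,Otani,GP}, which are time-periodic and independent of one coordinate. The oldest family consists of two modulated Beltrami waves,
\begin{equation}\label{eq:waves}
u=q(t)\,(0,\sin x,\cos x)+p(t)\,(\sin y,0,-\cos y).
\end{equation}
Bayly and Childress \cite{BC} switch the two waves on alternately. Otani \cite{Otani} takes $q=2\cos^2t$ and $p=2\sin^2t$, so that each envelope has area $\pi$ per period. As far as we know, fast dynamo action has not been proved for any of these flows at a specified amplitude.

We give a criterion that can be checked on a given flow, and we check it for the flow of Bayly and Childress.

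\subsection{Preliminaries and main results}
Let $\T=\R/2\pi\Z$. We consider time-periodic fields $u=(v,w)$ on $\T^2\times\R$, whose horizontal part $v$ and vertical part $w$ are independent of $z$. For $B=\e^{ikz}(B_\perp,B_3)$ with $k\neq0$, equation \eqref{eq:dynamo} reduces to
\begin{equation}\label{eq:mode}
\partial_tB_\perp+(v\cdot\nabla)B_\perp-(B_\perp\cdot\nabla)v+ikwB_\perp=\eps(\Delta-k^2)B_\perp
\end{equation}
on $\T^2$, together with $B_3=ik^{-1}\operatorname{div}B_\perp$. Let $\gamma(\eps,k)$ be the largest real part of a Floquet exponent of \eqref{eq:mode}.

\subsubsection{Main results}
Our hypotheses H0--H3 are stated in Section \ref{s:hyp}. Informally, they say the following.
\begin{enumerate}
\item The flow is analytic in space. The vertical speed is largest at a hyperbolic fixed point $O$ of the horizontal motion.
\item A particle that leaves $O$ and comes back along a homoclinic orbit ends up lower than one that stays at $O$. The orbits for which this \emph{lag} is least are transverse, and they all have the same orientation.
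\end{enumerate}

\begin{theorem}\label{thm:criterion}
Let $u$ satisfy H0--H3. There are $\gamma_0,k_0,\eps_0,c>0$ such that, for every $\eps\in(0,\eps_0]$, the set
\[
\{k\in[k_0^{-1},k_0]:\ \gamma(\eps,k)\ge\gamma_0\}
\]
has Lebesgue measure at least $k_0^{-1}$. Moreover, for every such $\eps$, \eqref{eq:dynamo} has a nonzero real solution in $L^2(\T^2\times\R)$ with $\|B(t)\|_{L^2}\ge c\,\e^{\gamma_0t}\|B(0)\|_{L^2}$. In particular, $u$ is a fast dynamo.
\end{theorem}

\begin{theorem}\label{thm:waves}
The flow \eqref{eq:waves} satisfies H0--H3, and is therefore a fast dynamo, in the following cases.
\begin{enumerate}
\item[(a)] (Bayly--Childress flow.) The envelopes $q,p\ge0$ are bounded and periodic. The first is supported in the first half of the period and the second in the second half. Both have area $A$ per period, where $A=\pi$ or $A\ge7$.
\item[(b)] The envelopes are $q=c_l\cos^{2l}t$ and $p=c_l\sin^{2l}t$, normalised to have area $\pi$ on $[0,\pi]$, and the integer $l$ is sufficiently large.
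\end{enumerate}
\end{theorem}

The envelopes in (a) may be smooth. In (b) the flow is a trigonometric polynomial in space and time.

\begin{remark}
The growing wavenumber stays in a fixed compact range, but it may depend on $\eps$. We therefore do not obtain a fast dynamo on a fixed three-torus. The rate $\gamma_0$ is not explicit.
\end{remark}

\begin{remark}
Otani's flow is the case $l=1$ of (b), and we do not prove that it satisfies the hypotheses. A rough numerical integration, which is not a proof, suggests that it does: the two shortest homoclinic excursions have lags of about $9.9$ and $11.0$, and the first is transverse. Theorem \ref{thm:criterion} reduces the question to a computation on finitely many orbits of an ordinary differential equation.
\end{remark}

\subsection*{Notation}
We write $\D_r$ for the disc of radius $r$ centred at $0$, and $\D=\D_1$. A holomorphic map is called \emph{real} if it takes real values at real points. The spectral radius is denoted by $r(\cdot)$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $u$, but never on $\eps$ or on the large parameter $\nu$ of Section \ref{s:eigen}.

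\section{Strategy}

\subsection{Complex wavenumbers}
In the Lagrangian form of \eqref{eq:mode}, each trajectory carries the phase $\e^{ik\cdot\mathrm{lag}}$. For real $k$ all trajectories contribute, and the cancellations between them are hard to control. We replace $-ik$ by a complex number $s$ with large real part. A trajectory then has weight $\e^{-s\cdot\mathrm{lag}}$, so the leading contributions come from $O$ and from its homoclinic orbits of least lag $c_*$.

The fixed point alone supports a neutral mode, which is a rope of field along its unstable manifold. Each of the $N$ orbits of least lag returns flux to the rope, with weight $\pm\e^{-sc_*}$. The returning flux may then wait near $O$ for any number $m$ of periods. A growth rate $\mu$ should therefore satisfy
\[
1\approx\pm N\e^{-sc_*}\sum_m\e^{-\mu m}\approx\pm N\e^{-sc_*}/\mu .
\]
For a suitable $\operatorname{Im}s$ the solution $\mu$ is positive. The logarithm of the spectral radius is subharmonic and bounded above in $\{\Re s\ge0\}$. Hence it is also positive somewhere on the imaginary axis, that is, for real $k$.

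\subsection{Control of the other orbits}
The main work is to justify this balance uniformly in $\eps$. A small weight does not by itself make the other orbits harmless. A fold in a field line may return almost tangent to the stable manifold, and then be stretched for an arbitrarily long time.

We test the solution of the resolvent equation on short analytic curves. A curve can cross the stable manifold about $1/\mu$ times at the relevant scales, which is exactly enough to cancel the gain from the weight. Lemma \ref{lem:cover} shows that only a small fraction of the resulting folds can again be so degenerate, and this closes the estimates.

\subsection{Comparison with existing literature}
The closest result is \cite{CZSVsmooth}. Besides the autonomous examples, it proves fast dynamo action for two alternating horizontal shears followed by a suitably chosen vertical shear, when the horizontal shears are strong enough. There the evolution converges to a rank-one operator in the limit of strong chaos, on an anisotropic Sobolev space. That result holds on a fixed torus, which ours does not. In our approach the flow is fixed, and the rank-one structure comes from the choice of $s$. Pulsed flows of large amplitude were studied by formal asymptotics in \cite{Soward93}.

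We borrow several ideas. The use of subharmonicity to carry a lower bound from complex to real parameters goes back to Herman \cite{Herman} and Sorets--Spencer \cite{SS}. Concentration on extremal orbits is the zero-temperature limit of ergodic optimisation \cite{Jenkinson}. Norms defined by integration over curves are standard for hyperbolic maps \cite{GL}. The control of folds by reparametrisation is due to Yomdin \cite{Yomdin}, and was applied to dynamos in \cite{KY}. The amplification of flux by long passages near a saddle is familiar from Soward's work \cite{Soward87}.

\section{Analysis of the equations and admissible vector fields}

\subsection{Admissible vector fields}\label{s:hyp}
We normalise the period to $1$. Let $\varphi_t$ be the flow of $v$ from time $0$, and put $F=\varphi_1$.

\begin{itemize}
\item[H0] The field $u$ is measurable in $t$ and extends boundedly and holomorphically to a complex neighbourhood of $\T^2$. Also $\operatorname{div}v=0$.
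\item[H1] There is $O\in\T^2$ with $v(t,O)=0$ and $V(t,x):=w(t,O)-w(t,x)\ge0$. The function
\[
g(x)=\int_0^1V(t,\varphi_tx)\dd t
\]
vanishes only at $O$. The matrix $DF(O)$ has a real eigenvalue $\lambda$ with $|\lambda|>1$.
\end{itemize}

Write $S_mg=\sum_{0\le i<m}g\circ F^i$. The \emph{lag} of an orbit, or of an orbit segment, is the sum of $g$ along it. Let $W^u$ and $W^s$ be the unstable and stable manifolds of $O$. For a homoclinic point $x$, choose $e\ne0$ tangent to $W^u$ at $x$, and let $e^*$ be a left eigenvector of $DF(O)$ for $\lambda$. The \emph{transmission coefficient} of the orbit is
\[
\tau=\frac{\lim_{n\to+\infty}\lambda^{-n}e^*(DF^ne)}{\lim_{n\to-\infty}\lambda^{-n}e^*(DF^ne)} .
\]
It is nonzero exactly when the orbit is transverse. Let $c_*$ be the infimum of the lags of homoclinic orbits. We call a homoclinic orbit \emph{minimal} if its lag is $c_*$.

\begin{itemize}
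\item[H2] All minimal orbits have $\tau\ne0$, with the same sign.
\item[H3] Each of the two branches of $W^u$ contains a transverse homoclinic point.
\end{itemize}

\begin{lemma}[Consequences of H0--H3]\label{lem:cons}\leavevmode
\begin{itemize}
\item[P1] We have $c_*>0$, and the number $N$ of minimal orbits is finite and nonzero. There is $\delta\in(0,\frac12]$ such that every other homoclinic orbit has lag larger than $(1+2\delta)c_*$.
\item[P2] Fix a neighbourhood of $O$ and $\delta_1>0$. An orbit segment that leaves this neighbourhood, and whose two ends are close enough to $O$, has lag at least $(1-\delta_1)c_*$.
\item[P3] No arc of $W^u$ is contained in $W^s$.
\item[P4] Let flows $u_l$ satisfy H0--H1 with the same $O$. If $(F_l,g_l)\to(F,g)$ uniformly on a complex neighbourhood of $\T^2$, then $u_l$ satisfies H2--H3 for large $l$.
\end{itemize}
\end{lemma}

\begin{proof}
Take orbit segments of bounded lag whose ends tend to $O$, each containing a point $x_l$ outside a fixed neighbourhood of $O$. If $x_l\to x$, the lag of the whole orbit of $x$ is at most the lower limit of their lags. Since $g>0$ away from $O$, the point $x$ is homoclinic. This gives P2.

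Every homoclinic orbit leaves a fixed neighbourhood of $O$. The same argument therefore shows that $c_*$ is positive and attained. Suppose that the $x_l$ are homoclinic, with lags tending to $c_*$. Outside a long fixed time window their orbits have small lag, so they stay near $O$ and lie on the local invariant manifolds. A transverse intersection of two compact arcs is isolated, so $x_l=x$ for large $l$. This proves P1.

For P4, transverse homoclinic orbits persist. Hence H3 holds for $u_l$, and the least lag of $u_l$ is at most $c_*+o(1)$. By the preceding argument, minimal orbits of $F_l$ converge along subsequences to minimal orbits of $F$, with tails on the local manifolds. Their transmission coefficients converge as well.

For P3, take a maximal common arc. Suppose it ends at a point $x\ne O$ of $W^u$. If the parameter along $W^s$ tended to $0$ or $\infty$ there, then $x$ would be periodic, which is impossible. Otherwise $x$ is a point of $W^s$, and the arc continues by analyticity. So the arc is a whole branch of $W^u$, which contradicts H3.
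\end{proof}

\subsection{Reformulation of the kinematic dynamo equations}
Let $\varphi^\eps_t$ be the stochastic flow of $\dd x=v\dd t+\sqrt{2\eps}\dd\mathsf W_t$, where $\mathsf W$ is a planar Brownian motion. For $s\in\C$, define an operator on continuous complex one-forms on $\T^2$ by
\[
\cL_\eps(s)\alpha=\E\Big[\exp\Big(-s\int_0^1V(t,\varphi^\eps_t)\dd t\Big)\,(\varphi^\eps_1)^*\alpha\Big].
\]
This is the time-one map of a parabolic system. It is compact, it takes values in smooth forms, and it is entire in $s$. Since $V\ge0$,
\begin{equation}\label{eq:upper}
\|\cL_\eps(s)\|\le\e^{K}\quad\text{for }\Re s\ge0,\qquad K=\int_0^1\|Dv\|_{L^\infty}\dd t .
\end{equation}
By It\^o's formula and H0, the period map of \eqref{eq:mode} is the transpose of $\cL_\eps(-ik)$, multiplied by $\e^{-\eps k^2}$ and by a constant of modulus one. Thus
\begin{equation}\label{eq:rate}
\gamma(\eps,k)=\log r(\cL_\eps(-ik))-\eps k^2 .
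\end{equation}

\subsection{Relevant examples}
\begin{lemma}\label{lem:pulsed}
The flows of Theorem \ref{thm:waves}(a) satisfy H0--H3.
\end{lemma}

\begin{proof}
Take $O=(0,\pi)$. With $y=\pi+y'$, the period map is
\[
y'_i=y'_{i-1}+A\sin x_i,\qquad x_{i+1}=x_i-A\sin y'_i .
\]
Setting $X_{2i}=(-1)^ix_i$ and $X_{2i+1}=(-1)^iy'_i$, we obtain
\begin{equation}\label{eq:rec}
X_{n+1}+X_{n-1}=A\sin X_n,\qquad \text{lag}=A\,E,\qquad E=\sum_n(1-\cos X_n).
\end{equation}
Let $\lambda_0>1$ solve $\lambda_0+\lambda_0^{-1}=A$. Then $\lambda=-\lambda_0^2$, and H0--H1 hold. The linearised equation is $Y_{n+1}+Y_{n-1}=A\cos X_n\,Y_n$. If $Y^u$ is its solution with $Y^u_n\sim\lambda_0^n$ at $-\infty$, then $\tau=\lim_{n\to+\infty}\lambda_0^{-n}Y^u_n$. The maps $X\mapsto-X$ and $n\mapsto-n$ are symmetries of \eqref{eq:rec}. So H3 follows from H2, once a homoclinic orbit exists.

We use one estimate throughout. Suppose $X_i\to0$ as $i\to-\infty$, and $0<X_i\le b<\pi$ for all $i<n$. If $r\in(0,1)$ satisfies $r+r^{-1}\le A\sin b/b$, then
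\begin{equation}\label{eq:ratio}
X_n/\lambda_0\le X_{n-1}\le rX_n .
\end{equation}
Indeed $X_{i+1}-X_i/r\ge r(X_i-X_{i-1}/r)$, and we iterate backwards. The other bound follows in the same way from $\sin X\le X$. In particular, an orbit on the positive branch of $W^u$ stays positive and grows geometrically until it exceeds $b$.

\emph{Step 1: $A\ge7$.} We may take $b=1.4$ and $r=0.213$. Move along $W^u$ until $X_0$ first equals $1.4$. The quantity $A\sin X_0-2X_{-1}$ goes from $0$ to at least $6.30$, so it equals $2\pi$ somewhere. At that point $X_n\equiv X_{-n}$ modulo $2\pi$. This orbit is homoclinic, and
\[
E\le1-\cos1.4+\sum_{i\ge1}(1.4\,r^i)^2<0.93<\sqrt{1-4/A^2}.
\]
The same bound holds for every minimal orbit. Define $(H_0Y)_n=AY_n-Y_{n+1}-Y_{n-1}$ on $\ell^2(\Z)$, and put $U_n=A(1-\cos X_n)$. The operator $H_0$ is positive, and its inverse has diagonal entries $(A^2-4)^{-1/2}$. Hence $U^{1/2}H_0^{-1}U^{1/2}$ has trace less than $1$, and $H_0-tU>0$ for $0\le t\le1$. The transmission coefficient of $H_0-tU$ is continuous in $t$, equals $1$ at $t=0$, and vanishes only if there is a kernel. So $\tau>0$.

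\emph{Step 2: $A=\pi$, general bounds.} Call an index $n$ \emph{large} if $\operatorname{dist}(X_n,2\pi\Z)>1.3$. Consider an orbit on the positive branch of $W^u$, with first large index $0$. Then $1.3<X_0<\pi$. Apply \eqref{eq:ratio} with $(b,r)=(1.3,0.569)$, and then with $(b,r)=(0.74,0.41)$. We find $0.359X_n\le X_{n-1}\le0.41X_n$ for $n\le-1$. Consequently
\begin{equation}\label{eq:G}
\pi\sin X_{-1}-0.41X_{-1}\le X_0\le\pi\sin X_{-1}-0.359X_{-1}.
\end{equation}
Both bounds increase on $[0,1.3]$. Evaluating them gives
\begin{equation}\label{eq:table}
\begin{gathered}
X_0\ge1.3,\ 1.73,\ 1.97,\ 2.3\quad\text{implies, respectively,}\quad X_{-1}>0.48,\ 0.65,\ 0.8,\ 1;\\
X_0\le1.73,\ 1.97\quad\text{implies, respectively,}\quad X_{-1}<0.7,\ 0.83 .
\end{gathered}
\end{equation}
Since $X_1=\pi\sin X_0-X_{-1}$, it follows that
\begin{equation}\label{eq:next}
2.327<X_1<\pi\ \text{ if }X_0\le1.73,\qquad 2.06<X_1<\pi\ \text{ if }X_0\le1.97 .
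\end{equation}
By symmetry, the same statements apply backwards from the last large index of a homoclinic orbit.

When $X_{-1}=1.12$, \eqref{eq:G} gives $X_0>2.368$, and hence $\pi\sin X_0<2X_{-1}$. The opposite inequality holds near $O$. So there is a symmetric homoclinic orbit with $X:=X_{\pm1}<1.12$ and $\sin X_0=2X/\pi$. For this orbit
\[
E\le1+\sqrt{1-(2X/\pi)^2}+2(1-\cos X)+\sum_{i\ge1}(0.41^iX)^2<3.09,
\]
because the bound increases with $X$.

\emph{Step 3: a minimal orbit has only one large index.} Suppose that the first large index is $0$ and the last is $n_1\ge1$. By \eqref{eq:table}, the terms of $E$ with $n\le0$ sum to more than $0.845$, and to more than $1.69$ if $X_0\ge1.97$. The same holds at the other end. Since $2\cdot1.69>3.09$, we may assume $X_0<1.97$, after reversing $n$ if necessary. Then $1-\cos X_1>1.469$ by \eqref{eq:next}. There are three cases.
\begin{itemize}
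\item If $n_1\ge2$, then $E>2\cdot0.845+1.469>3.09$.
\item If $n_1=1$ and $X_0\le1.73$, then $X_1>2.327$ and so $X_2>1$. This gives $2.3<X_0+X_2=\pi\sin X_1<2.29$.
\item If $n_1=1$ and $X_0>1.73$, then $X_{-1},X_0,X_1,X_2$ exceed $0.65$, $1.73$, $2.06$, $0.8$ respectively. This gives $E>3.13$.
\end{itemize}
Each case is a contradiction.

\emph{Step 4: the sign of $\tau$.} Let $0$ be the only large index. By \eqref{eq:next}, $X_0>1.97$, so $\cos X_0<0$. For $n\le-2$ we have $\pi\cos X_n>2.7$, so by induction $0<Y^u_{n-1}\le Y^u_n/2$ for $n\le-1$. Then $Y^u_0\ge(\pi\cos1.3-\frac12)Y^u_{-1}>0$, and therefore $Y^u_1<0$. In the same way, the solution $Y^s_n\sim\lambda_0^{-n}$ at $+\infty$ has $Y^s_0,Y^s_1>0$. The Wronskian is constant, so
\[
(\lambda_0-\lambda_0^{-1})\tau=Y^u_1Y^s_0-Y^u_0Y^s_1<0 .\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:criterion} and \ref{thm:waves}}

The following proposition is proved in Section \ref{s:eigen}.

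\begin{proposition}\label{prop:main}
Under H0--H3 there are $s_0\in\C$ with $\Re s_0>0$, and $\mu_*>0$, such that $r(\cL_\eps(s_0))\ge\e^{\mu_*/2}$ for all sufficiently small $\eps>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Vesentini's theorem \cite{Ves} states that the logarithm of the spectral radius of a holomorphic family of bounded operators is subharmonic. By \eqref{eq:upper}, $\log r(\cL_\eps(s))\le K$ on the closed right half-plane. Let $\mathsf P$ be the harmonic measure of that half-plane at $s_0$, which does not depend on $\eps$. Then
\[
\frac{\mu_*}2\le\int_\R\log r(\cL_\eps(-ik))\dd\mathsf P(k).
\]
So the set where the integrand is at least $\mu_*/4$ has $\mathsf P$-measure at least $\mu_*/(4K)$. The measure $\mathsf P$ has a bounded density, and $\gamma(\eps,-k)=\gamma(\eps,k)$. For $k_0$ large, independently of $\eps$, this set therefore meets $[k_0^{-1},k_0]$ in Lebesgue measure at least $k_0^{-1}$. By \eqref{eq:rate}, $\gamma(\eps,k)>\gamma_0:=\mu_*/8$ there once $\eps k_0^2<\mu_*/8$.

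By analytic perturbation theory, there is an interval of such $k$ on which a growing Floquet mode can be chosen continuously. Integrate these modes in $k$ and add the complex conjugate. Plancherel's theorem gives the growth bound at integer times, and the energy inequality extends it to all times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:waves}]
Part (a) is Lemma \ref{lem:pulsed}. In (b), use the period $[-\pi/4,3\pi/4]$. As $l\to\infty$, the envelope $q$ concentrates at $t=0$ and $p$ at $t=\pi/2$. So $(F_l,g_l)$ converges, on a complex neighbourhood of $\T^2$, to the pair of case (a) with $A=\pi$. Hypotheses H0--H1 hold for large $l$ with $O=(0,\pi)$, and P4 gives H2--H3.
\end{proof}

\section{Construction of the unstable eigenvalue: proof of Proposition \ref{prop:main}}\label{s:eigen}

\subsection{Choice of parameters}
After doubling the period we may assume $\lambda>1$. By Moser's theorem \cite{Moser}, an analytic area-preserving map has real-analytic coordinates $(a,b)$ near a hyperbolic fixed point in which
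\[
F(a,b)=\big(\Lambda(ab)\,a,\ b/\Lambda(ab)\big),\qquad\Lambda(0)=\lambda .
\]
Put $g^u(a)=\sum_{i\ge1}g(\lambda^{-i}a,0)$ and $g^s(b)=\sum_{i\ge0}g(0,\lambda^{-i}b)$.

Fix a small $\delta_1>0$. We dilate the coordinates so that the complex bidisc $\BB=\{|a|,|b|\le10\lambda\}$ is a very small neighbourhood of $O$. Note that $g(a,b)-g(a,0)-g(0,b)=O(ab)$. Hence, if $|b|\le3$ and $\lambda^m|a|\le5\lambda$, the orbit of $(a,b)$ stays in $\BB$ up to time $m$, and
\begin{equation}\label{eq:passage}
\begin{aligned}
F^m(a,b)&=(\lambda^ma,0)+O\big((1+m)\lambda^{-m}\big),\\
S_mg(a,b)&=g^s(b)+g^u(\lambda^ma)+O\big((1+m)\lambda^{-m}\big).
\end{aligned}
\end{equation}
If the dilation is large enough, the first coordinate of $F^m(a,b)$ is within one percent of $\lambda^ma$. Also $S_mg$, $g^u$ and $g^s$ are then at most $\delta_1c_*$ in modulus. By P2 we can further arrange that
\begin{equation}\label{eq:excursion}
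\text{a real orbit segment that leaves $\BB$ and returns to it has lag at least }(1-\delta_1)c_* .
\end{equation}

Let $\nu$ be large. Set $s=c_*^{-1}\log\nu$ if the minimal orbits have $\tau>0$, and $s=c_*^{-1}(\log\nu+i\pi)$ otherwise. In both cases
\begin{equation}\label{eq:s}
\operatorname{sign}(\tau)\,\e^{-sc_*}=\nu^{-1}.
\end{equation}
We also put
\[
\mu_*=\frac N\nu,\quad L=\log\nu,\quad J=\lceil4\nu L\rceil,\quad\theta=\frac1J,\quad n=\lceil\nu^{\delta/10}\rceil,\quad j=n^2,\quad\eta=\lambda^{-j/2}.
\]
The parameter $\mu$ ranges over the disc $|\mu-\mu_*|\le\mu_*L^{-2}$. On it $|\e^{-\mu J}|\le\nu^{-3}$.

We write $P\prec Q$ for $P\lesssim\nu^{C\delta_1}Q$, where $C$ is an absolute constant. This notation is used a bounded number of times, so we can choose $\delta_1$ such that always $C\delta_1\le\delta/100$. We fix $\nu$ first and then let $\eps\to0$. The symbol $o(1)$ refers to this limit.

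Suppose that $\cL_\eps(s)$ has no eigenvalue $\e^\mu$ with $\mu$ in the disc. We shall reach a contradiction, which proves the proposition with $s_0=s$. Choose $a_0\in[1,1.1]$ such that the points $(\pm a_0,0)$ are not on minimal orbits. Let
\[
\beta=\chi(a)\chi_0(b)\,\e^{sg^u(a)}\dd a ,
\]
where $\chi\in C_c^\infty(a_0,\lambda a_0)$ has integral $1$, and $\chi_0\in C_c^\infty(-1,1)$ equals $1$ near $0$. By assumption, the equation
\[
\alpha=\beta+\e^{-\mu}\cL_\eps(s)\alpha
\]
has a smooth solution $\alpha$, which is holomorphic in $\mu$.

\subsection{Curves and their norms}
Fix $\rho_0>0$ much smaller than the width of the complex neighbourhood in H0, and much larger than the diameter of $\BB$. A \emph{curve} is a real holomorphic map $\xi:\D\to\C^2$ with $|\xi-\xi(0)|\le\rho_0$. An \emph{atom} is a triple $(\xi,\omega,I)$, where $\xi$ is a curve, $\omega$ is holomorphic on $\D$ with $|\omega|\le1$, and $I\subset[-\frac12,\frac12]$ is an interval. We set
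\[
\Psi(\xi,\omega,I)=\int_I\omega\,\xi^*\alpha,\qquad\Phi(\xi,\omega,I)=\int_I\omega\,\xi^*\beta .
\]
The distance between two atoms is
\[
d=\min\{1,\ \|\xi-\xi'\|_\infty+\|\omega-\omega'\|_\infty+|I\triangle I'|\}.
\]
For a class $\cC$ of curves, define
\[
\|\cC\|=\sup|\Psi|+\sup\frac{|\Psi(\xi,\omega,I)-\Psi(\xi',\omega',I')|}{d^\theta},
\]
where the suprema are over atoms with curves in $\cC$. These numbers are finite, since $\alpha$ is smooth.

A \emph{chart} is a real univalent map $\psi:\D\to\D_{3/4}$ with $|\psi'|\ge\e^{-O(J)}$ on $[-\frac12,\frac12]$. Its \emph{core} is $\psi([-\frac12,\frac12])$. We say that a curve lies \emph{robustly} in $\cC$ if all curves within distance $\e^{-J}$ of it lie in $\cC$. Let $\cA$ be the class of all curves, and put $W=\|\cA\|$.

\begin{lemma}\label{lem:transfer}
Suppose that for each $\xi\in\cC$ we are given charts $\psi_i$, whose cores cover $[-\frac12,\frac12]$, and integers $m_i\le2J$. Assume that:
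\begin{itemize}
\item the iterates of $\xi\circ\psi_i$ up to time $m_i$ stay well inside the domain of H0;
\item $F^{m_i}\circ\xi\circ\psi_i$ lies robustly in a class $\cC_i$;
\item $|\exp(-sS_{m_i}g\circ\xi\circ\psi_i)|\le w_i$, where $w_i\ge\nu^{-4}$.
\end{itemize}
Then
\[
\|\cC\|\lesssim\sup_{\xi\in\cC}\sum_i\Big(w_i\,|\e^{-\mu m_i}|\,\|\cC_i\|+\text{\rm source}_i\Big)+o(1)(W+1).
\]
Here $\text{\rm source}_i$ bounds the integrals of $\beta$ over the earlier iterates of the $i$-th piece, with their weights and their factors $\e^{-\mu m}$.
\end{lemma}

\begin{proof}
Split $[-\frac12,\frac12]$ into intervals, one inside each core, and intersect them with $I$. On the $i$-th piece, iterate the equation for $\alpha$ exactly $m_i$ times. By the Markov property, $\Psi$ of the piece equals $\e^{-\mu m_i}$ times the expectation of $\Psi$ of its random image, plus the source terms. The image carries the weight $\omega\exp(-s\int_0^{m_i}V)$.

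Consider the event $\sup_{t\le2J}|\mathsf W_t|\le\eps^{-1/4}$. On it, the random maps and weights are within $o(1)$ of the deterministic ones, on complex neighbourhoods of the pieces. So the images lie in $\cC_i$, with weights at most $2w_i$.

The complementary event has probability $o(1)$. For every Brownian path, the maps and weights extend holomorphically to a neighbourhood of $\T^2$, with bounds that depend only on $\nu$. Hence this event contributes $o(1)(W+1)$, both to values and to H\"older quotients. This proves the bound for $\sup|\Psi|$.

Now take two atoms at distance $d$, and let $C_1$ be a large constant. If $d\ge\e^{-C_1J}$, then $d^\theta\ge\e^{-C_1}$, and the bound just proved suffices. If $d<\e^{-C_1J}$, use the charts and times of the first atom for both. By Gronwall's inequality, corresponding images are at distance at most $\e^{CJ}d$, after their weights are divided by $2w_i$. Both lie in $\cC_i$, by robustness. Since $(\e^{CJ}d)^\theta=\e^Cd^\theta$, the H\"older bound follows. The source terms are treated in the same way.
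\end{proof}

The proof applies equally to a part of the parameter interval whose endpoints are $\e^{O(J)}$-Lipschitz functions of $\xi$. In each application below, a piece meets the support of $\beta$ at $O(1)$ times, and has bounded size at those times. Each meeting contributes $\prec1$ times the current weight. The terms $o(1)(W+1)$ can be absorbed in all our final inequalities, and we omit them.

\subsection{Excursions}
Let $\cK=\{(a,0):a\in\R,\ \frac14\le|a|\le5\lambda\}\subset W^u$. Each $x\in\cK$ has a complex neighbourhood $U_x$ and a time $m$ of one of the following three types.
\begin{itemize}
\item[(M)] The point $x$ is on a minimal orbit. Then we take $F^mx\in\{a=0\}$ and $F^mU_x\subset\{|a|,|b|\le1\}$. By \eqref{eq:excursion}, $|\e^{-sS_mg}|\prec\nu^{-1}$ on $U_x$.
\item[(D)] The point $x$ is homoclinic but not minimal. Then we take $F^mU_x\subset\{|a|,|b|\le1\}$. By P1, we can arrange $|\e^{-sS_mg}|\lesssim\nu^{-1-\delta}$ on $U_x$.
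\item[(F)] The point $x$ is not homoclinic, so $S_mg(x)\to\infty$. Then we take $F^mU_x$ of small diameter, with $|\e^{-sS_mg}|\lesssim\nu^{-3}$ on $U_x$.
\end{itemize}
The sets $U_x$ and the times $m$ do not depend on $\nu$. Choose a finite subcover, and let $4h$ be a Lebesgue number for it. In types (M) and (D), the function $a\mapsto a\circ F^m(a,0)$ does not vanish identically, by P3. So there is an integer $\kappa\ge1$ such that its maximum modulus on any real interval of length $\ell$ is $\gtrsim\ell^\kappa$.

We can now define the remaining classes of curves. The constant $c_1>0$ below is small, and $c_0$ comes from Lemma \ref{lem:cover}.
\begin{itemize}
\item $\cA_0$: curves with values in $\{|a|,|b|\le2\}$. Put $W_0=\|\cA_0\|$.
\item $\cT$ (\emph{tame curves}): curves in $\cA_0$ with $\max_{[-1/2,1/2]}|a\circ\xi|\ge\e^{-2\kappa n}$. Put $Y=\|\cT\|$.
\item $\cX$ (\emph{outgoing curves}): curves with values in $\{\frac13\le|a|\le4\lambda,\ |b|\le3\}$.
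\item $\cN$ (\emph{thin curves}): curves in $\cX$ with oscillation at most $h$, such that the interval $a\circ\xi([-\frac12,\frac12])$ has length $\ell\ge\e^{-n}$ and $|b\circ\xi|\le c_1\ell^\kappa$.
\item $\cE$ (\emph{graphs}): curves in $\cX$ with oscillation at most $h$, with $|b\circ\xi|\le\eta$, and with $|(a\circ\xi)'|\ge c_0$ on $\D_{3/4}$. Put $Z=\|\cE\|$.
\end{itemize}

\begin{lemma}\label{lem:exc}
We have
\[
W\prec W_0+1,\qquad\|\cX\|\prec\nu^{-1}W+1,\qquad\|\cN\|\prec\nu^{-1}Y+\nu^{-3}W+1 .
\]
\end{lemma}

\begin{proof}
Follow a real point until it lies in $\{|a|,|b|\le1\}$ or its lag exceeds $4c_*$. This takes a bounded time, because $g$ is bounded below outside that box. Cover a curve by $O(1)$ small affine charts, and stop each chart at the time given by its centre. Lemma \ref{lem:transfer} gives $W\prec W_0+\nu^{-3}W+1$, and the middle term is absorbed.

A point of a curve in $\cX$ leaves $\BB$ in bounded time. We start the same procedure after that. By \eqref{eq:excursion}, all weights are then $\prec\nu^{-1}$.

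A curve in $\cN$ lies in one set $U_x$ of the finite cover. In type (F) we obtain $\nu^{-3}W$. In types (M) and (D), the maximum of $|a\circ F^m\circ\xi|$ on $[-\frac12,\frac12]$ is $\gtrsim\ell^\kappa$, provided $c_1$ is small. So the image is robustly tame, and its weight is $\prec\nu^{-1}$.
\end{proof}

\subsection{Passages near the fixed point}
\begin{lemma}\label{lem:passage}
We have $W\prec\nu^2(Z+1)$ and $Y\prec j^2\nu(Z+1)$.
\end{lemma}

\begin{proof}
Let $\xi\in\cA_0$ and $P=a\circ\xi$. We use the charts of Lemma \ref{lem:cover}. A chart of level $c$ is iterated $m$ times, where $m\ge0$ is least with $\lambda^m|c|\ge1$. By \eqref{eq:passage}, its image lies robustly in $\cX$, with weight $\prec1$.

First apply Lemma \ref{lem:cover} with $\e^{-\ell}=\lambda^{-j}$. This covers the set $\{|P|\ge\lambda^{-j}\}$ by $O(j^2)$ charts, which contribute $\prec j^2(\|\cX\|+1)$.

To cover the rest, apply it with $\e^{-\ell}=\lambda^{-J}$. We keep only the charts that meet $\{|P|\le\lambda^{-j}\}$. For those with a level, the error in \eqref{eq:passage} is $O(j\lambda^{-j})$, which is much smaller than $\eta$ and $\e^{-2\kappa n}$. There are four kinds of chart.
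\begin{itemize}
\item Regular charts give curves in $\cE$. There are $O(J)$ of them for each $m$, and $\sum_m|\e^{-\mu m}|\lesssim\nu$. They contribute $\prec J\nu(Z+1)$.
\item There are $O(J)$ charts that are neither regular nor flat. They give curves in $\cN$.
\item There are $O(J/n)$ flat charts. They give curves in $\cX$.
\item There are $O(J)$ charts on which $|P|\le4\lambda^{-J}$. We iterate them $J$ times and obtain curves in $\cA$, with the factor $|\e^{-\mu J}|\le\nu^{-3}$.
\end{itemize}
We have $J\prec\nu$ and $j^2\le J/n$. So Lemmas \ref{lem:transfer} and \ref{lem:exc} give
\[
W\prec\nu^2(Z+1)+Y+n^{-1}W .
\]

If $\xi$ is tame, the last statement of Lemma \ref{lem:cover} replaces these counts by $O(n)$. We then put all non-regular charts with a level in $\cX$, and obtain
\[
Y\prec n\nu(Z+1)+j^2(\nu^{-1}W+1).
\]
Substitute this into the previous inequality. The factors $n^{-1}$ and $j^2\nu^{-1}$ beat the loss $\nu^{\delta/100}$ in $\prec$, so the terms containing $W$ are absorbed. Both bounds follow.
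\end{proof}

\subsection{The renewal equation}
Fix a small complex neighbourhood $U$ of $[0,\log\lambda]$. On $U$ define
\[
\Gamma_\pm(\sigma)=(\pm a_0\e^\sigma,0),\qquad\omega_\pm(\sigma)=\exp\big(-sg^u(\pm a_0\e^\sigma)\big).
\]
Let $\cG_\pm$ be the set of real holomorphic maps $\Gamma$ with $\|\Gamma-\Gamma_\pm\|_{L^\infty(U)}\le\eta$. For $\Gamma\in\cG_\pm$ put
\[
\Psi(\Gamma)=\pm\int_0^{\log\lambda}\omega_\pm\,\Gamma^*\alpha ,
\]
and define $\Phi(\Gamma)$ in the same way. Both branches are thus oriented by increasing $a$. We have $\Phi(\Gamma_+)=1$ and $\Phi(\Gamma_-)=0$. Set
\[
\fm=\Psi(\Gamma_+)+\Psi(\Gamma_-),\qquad M=|\Psi(\Gamma_+)|+|\Psi(\Gamma_-)|,\qquad X=X_++X_- ,
\]
where $X_\pm$ is the $\theta$-H\"older seminorm of $\Psi$ on $\cG_\pm$.

Each minimal orbit meets the real arcs of $\Gamma_+$ and $\Gamma_-$ in exactly one point $x_l$, where $1\le l\le N$. This point is interior. Let $m_l$ be its time in (M).

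\begin{lemma}\label{lem:renewal}
For $\Gamma\in\cG_\pm$,
\begin{equation}\label{eq:renewal}
\Psi(\Gamma)=\Phi(\Gamma)+\frac1\nu\sum_{x_l\in\Gamma_\pm}\sum_{m=j}^{J}\e^{-\mu(m_l+m)}\,\E'\big[\Psi(\Gamma_{l,m,+})+\Psi(\Gamma_{l,m,-})\big]+R(\Gamma).
\end{equation}
Here $\E'$ is the expectation restricted to an event of probability $1-o(1)$. On that event $\Gamma_{l,m,\pm}\in\cG_\pm$, and the maps $\Gamma\mapsto\Gamma_{l,m,\pm}$ have Lipschitz constant $O(m\lambda^{-m})$. The supremum and the $\theta$-H\"older seminorm of $R$ are at most $\nu^{-\delta/2}(M+X+1)$.
\end{lemma}

\begin{proof}
We decompose in the same way a map $\Gamma\in\cG_\pm$ and an atom with curve in $\cE$. Denote either curve by $\xi$. It lies within $O(\eta)$ of $W^u$.

Fix small intervals in $\cK$ around the points of minimal orbits. Near such a point $x_l$, put $P=a\circ F^{m_l}\circ\xi$. By H2, $P$ is univalent there and $|P'|\asymp1$. We take the intervals so small that $|P|\le\lambda^{-m_0}$ on them, where $m_0$ is a large constant.

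\emph{Step 1: the main pieces.} For $j\le m\le J$, define $\psi_{m,\pm}$ on $U$ by
\[
P(\psi_{m,\pm}(\sigma))=\pm\lambda^{-m}a_0\e^\sigma .
\]
The images of $[0,\log\lambda]$ under these maps tile the set $\{a_0\lambda^{-J}\le|P|\le a_0\lambda^{1-j}\}$. For $\xi=\Gamma$ we use all of them. For an atom we use those that lie in $I$, at a distance from $\partial I$ at least their own length. Let $\Gamma_{l,m,\pm}$ be the image of $\xi\circ\psi_{m,\pm}$ under the random flow at time $m_l+m$.

On the event used in Lemma \ref{lem:transfer}, \eqref{eq:passage} gives
\[
\|\Gamma_{l,m,\pm}-\Gamma_\pm\|_{L^\infty(U)}\lesssim m\lambda^{-m}\ll\eta .
\]
For $\xi=\Gamma$, the construction is holomorphic in $\Gamma$, and this bound holds on a ball of \emph{complex} maps around $\Gamma_\pm$ whose radius does not depend on $\nu$. Cauchy's estimate then gives the Lipschitz constant $O(m\lambda^{-m})$. For an atom, the crude Lipschitz constant $\e^{O(J)}$ will suffice.

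By \eqref{eq:passage} again, the weight carried by the image is $w\,\omega_\pm$, up to an error $\prec\nu^{-1}\eta$. Here $w$ is a constant with $|w|\prec\nu^{-1}$, determined by the value of $\xi$ and of its weight at the zero of $P$.

For $\xi=\Gamma$ we may take $w=\e^{-sc_*}$. Indeed, the lags $g^u(x_l)$, $S_{m_l}g(x_l)$ and $g^s(F^{m_l}x_l)$ add up to $c_*$, and the zero of $P$ is within $O(\eta)$ of $x_l$. The function $P$ increases with $a$ exactly when $\tau>0$, so each image has orientation $\operatorname{sign}\tau$. Together with \eqref{eq:s}, this gives the sum in \eqref{eq:renewal}.

Each image is a union of $O(1)$ curves in $\cE$. Hence the errors in the weights contribute $\prec\eta Z$ in total. The main pieces do not meet the support of $\beta$ during their passage near $O$.

\emph{Step 2: the other pieces.} They are of three kinds.
\begin{itemize}
\item Outside the small intervals, use a finite cover by sets of types (D) and (F). This gives $O(1)$ charts. In type (D) the images are robustly tame, by P3 and because $\eta$ is small. The contribution is $\prec\nu^{-1-\delta}Y+\nu^{-3}W$.
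\item Inside the small intervals, the leftover set where $|P|\ge\lambda^{-J}$ is covered by $O(j)$ affine charts. Each has a centre $\zeta$ and a radius equal to a small multiple of $|P(\zeta)|$. Iterate it until $|a|\in[1,\lambda)$ at the centre. The image has $\ell\gtrsim1$ and $|b|\lesssim\lambda^{-m_0}$, so it lies robustly in $\cN$ if $m_0$ is large. The contribution is $\prec j\nu^{-1}(\|\cN\|+1)$.
\item The set where $|P|\lesssim\lambda^{-J}$ needs $O(1)$ charts. It contributes $\prec\nu^{-3}W$.
\end{itemize}
Since the endpoints of the leftover intervals are $\e^{O(J)}$-Lipschitz in $\xi$, Lemma \ref{lem:transfer} bounds the H\"older quotients of these pieces as well.

For $\xi=\Gamma$, the source at time zero is $\Phi(\Gamma)$. The later sources not yet counted have weight $\prec\nu^{-1}$, by \eqref{eq:excursion}. For an atom, the sources are $\prec1$.

By Lemmas \ref{lem:exc} and \ref{lem:passage}, everything except the main terms and the initial source is therefore
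\begin{equation}\label{eq:rest}
\prec\big(j^2\nu^{-\delta}+j^3\nu^{-1}+\eta\big)(Z+1)\prec\nu^{-3\delta/5}(Z+1),
\end{equation}
both in supremum and in H\"older seminorm.

\emph{Step 3: closing the estimate.} For an atom with curve in $\cE$, the coefficients of the main terms have total modulus $\prec\nu^{-1}\sum_m|\e^{-\mu m}|\prec1$. On $\cG_\pm$ we have $|\Psi|\le M+X$. Two atoms at distance less than $\e^{-C_1J}$ are compared using the same indices $(l,m,\pm)$, exactly as in Lemma \ref{lem:transfer}. We obtain
\[
Z\prec M+X+1+\nu^{-3\delta/5}Z,
\]
and so $Z\prec M+X+1$. Inserting this in \eqref{eq:rest} gives the bound on $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
For $\Gamma\in\cG_\pm$ we have $|\Psi(\Gamma)-\Psi(\Gamma_\pm)|\le X_\pm$. So each bracket in \eqref{eq:renewal} differs from $\fm$ by at most $X$. Evaluating \eqref{eq:renewal} at $\Gamma_\pm$ gives $M\lesssim|\fm|+X+1$.

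Next take H\"older seminorms in \eqref{eq:renewal}, and add the two branches. The seminorm of $\Phi$ is $\prec\eta^{1-\theta}$, which is negligible. Hence
\[
X\le\frac N\nu\sum_{m=j}^J\e^{-m\Re\mu}\,(Cm\lambda^{-m})^\theta\,X+C\nu^{-\delta/2}(|\fm|+X+1).
\]
The coefficient of $X$ in the first term is at most
\[
\frac{\mu_*\,(CJ)^\theta}{\Re\mu+\theta\log\lambda}\le1-\frac cL .
\]
This holds because $\Re\mu\ge\mu_*(1-L^{-2})$, $\theta\asymp\mu_*/L$ and $(CJ)^\theta=1+O(\nu^{-1})$. It follows that
\[
X\lesssim L\,\nu^{-\delta/2}(|\fm|+1).
\]

Finally, add the equations \eqref{eq:renewal} for $\Gamma_+$ and $\Gamma_-$. We have
\[
\frac1\nu\sum_{l=1}^N\sum_{m=j}^J\e^{-\mu(m_l+m)}=\frac{\mu_*}\mu+O(j/\nu),
\]
and therefore
\begin{equation}\label{eq:final}
\Big(1-\frac{\mu_*}{\mu}\Big)\fm(\mu)=1+O\big(L\,\nu^{-\delta/2}(|\fm(\mu)|+1)\big).
\end{equation}
On the circle $|\mu-\mu_*|=\mu_*L^{-2}$, this gives $|\fm|\lesssim L^2$. Since $\fm$ is holomorphic, the same bound holds at $\mu=\mu_*$. At that point \eqref{eq:final} reads $0=1+O(L^3\nu^{-\delta/2})$, which is false for large $\nu$.

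So, for one fixed large $\nu$ and all small $\eps$, the operator $\cL_\eps(s)$ has an eigenvalue $\e^\mu$ with $\mu$ in the disc. In particular $\Re\mu\ge\mu_*/2$.
\end{proof}

\appendix
\section{A covering lemma for analytic functions}

Let $P$ be real holomorphic on $\D$, with $|P|\le2$. Let $n$ be large and let $\ell\ge2n$, with $\ell=O(J)$. The \emph{levels} are the numbers $c=\pm2\e^{-i/4}$, for integers $i\ge0$, with $|c|\ge\e^{-\ell}/2$.

A chart $\psi$ \emph{has level $c$} if $|P\circ\psi-c|\le|c|/3$ and the oscillation of $P\circ\psi$ is at most $h|c|/(4\lambda)$. Such a chart is \emph{regular} if $|(P\circ\psi)'|\ge2c_0|c|$. It is \emph{flat} if the image of its core under $P$ has length less than $2\e^{-n}|c|$.

\begin{lemma}\label{lem:cover}
There is $c_0>0$, depending only on $h$ and $\lambda$, such that $[-\frac12,\frac12]$ is covered by the cores of charts with the following properties, where $d=\ell$.
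\begin{enumerate}
\item There are $O(d)$ charts on which $|P|\le4\e^{-\ell}$. All the others have a level, and there are $O(d)$ of them at each level.
\item Among the charts with a level, only $O(d)$ in total are not regular.
\item Only $O(1+d/n)$ are flat.
\end{enumerate}
If $\max_{[-1/2,1/2]}|P|\ge\e^{-2\kappa n}$, then the set $\{|P|\le\lambda^{-n^2}\}\cap[-\frac12,\frac12]$ has such a cover with $d=n$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to proper maps.} Let $Q$ be a Taylor polynomial of $P$, of degree $O(\ell)$, with $|P-Q|\le\e^{-2\ell}$ on $\D_{3/4}$. This error is negligible in all the statements. Consider the discs $\Delta_c=\{|\zeta-c|<|c|/2\}$ and $\Delta_0=\D_{3\e^{-\ell}}$. For each $x\in[-\frac12,\frac12]$, the value $Q(x)$ lies in the concentric half of one of these discs.

Each component $\Omega$ of $Q^{-1}(\Delta_c)$ is simply connected, and $Q:\Omega\to\Delta_c$ is proper of some degree $d_\Omega$. For each $c$, these degrees sum to $O(d)$. The function $Q$ has $O(d)$ critical points.

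In the last case of the lemma we take $Q=P$ instead. By Jensen's formula and Cartan's minimum modulus estimate \cite{Levin}, $P$ has $O(n)$ zeros in $\D_{3/4}$, and $|P|\ge\e^{-O(n)}$ on some circle $|\zeta|=\rho\in[0.6,0.7]$. So $P$ is a proper map of degree $O(n)$ from $\D_\rho\cap\{|P|<\e^{-Cn}\}$ onto a disc, and it has $O(n)$ critical points there. That disc contains all the relevant $\Delta_c$. The preceding statements therefore hold with $d=n$.

\emph{Step 2: the charts.} Let $x\in\Omega\cap[-\frac12,\frac12]$, with $Q(x)$ in the half disc. Let $h_1$ be a small multiple of $h$.

If $\operatorname{dist}(x,\partial\Omega)>1/40$, use the chart $\psi(\zeta)=x+h_1\zeta/40$. A total of $O(1)$ such charts covers all these points, over all levels. We count them as possibly flat.

Otherwise, let $\phi_x:\D\to\Omega$ be the real Riemann map with $\phi_x(0)=x$, and put $\psi(\zeta)=\phi_x(h_1\zeta)$. By Koebe's theorems, $\psi(\D)\subset\D_{3/4}$, and
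\[
|\psi'|\gtrsim\operatorname{dist}(x,\partial\Omega)\gtrsim\e^{-\ell}.
\]
If $c\ne0$, the chart has level $c$, by Schwarz's lemma. In each $\Omega$ we keep a maximal family of centres $x$ that are $h_1/10$-separated in the hyperbolic metric. Their cores cover the remaining points.

\emph{Step 3: counting.} Let $G$ be the Green function of $\Omega$. Let $f$ be $Q$ followed by the affine map of $\Delta_c$ onto $\D$. Then $f\circ\phi_x$ is a Blaschke product of degree $d_\Omega$. At each centre $x$,
\[
\sum_{f(\zeta)=0}G(x,\zeta)=-\log|f(x)|\ge\log2 .
\]
The centres are separated points on one hyperbolic geodesic, and $G$ decays exponentially with hyperbolic distance. So $\sum_x\min\{G(x,\zeta),1\}\lesssim1$ for every $\zeta$. Hence $\Omega$ carries $O(d_\Omega)$ charts, which proves (1).

If $d_\Omega=1$, then $f\circ\phi_x$ is a M\"obius map, and the chart is regular for a suitable $c_0$. If $d_\Omega\ge2$, then $d_\Omega$ is at most twice the number of critical points in $\Omega$. Each critical value lies in $O(1)$ of the discs. So
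\begin{equation}\label{eq:degrees}
\sum_{d_\Omega\ge2}d_\Omega\lesssim d,
\end{equation}
where the sum is over all levels. This proves (2).

\emph{Step 4: flat charts.} Let $f_1$ be a finite Blaschke product with zeros $\zeta_i$ and $|f_1(0)|\le0.9$. On the unit circle,
\[
|f_1'|\ge\frac12\sum_i(1-|\zeta_i|)\ge\frac12\Big(1-\prod_i|\zeta_i|\Big)\ge\frac1{20}.
\]
Apply Jensen's formula to $f_1'$, where $f_1=f\circ\phi_y$ and $y$ is any point of a core. This gives
\[
\log\frac1{|(f\circ\phi_y)'(0)|}\le\log20+\sum_{\zeta\in\Omega,\ Q'(\zeta)=0}G(y,\zeta).
\]
Average this over each core, and sum over the charts of $\Omega$. The cores have bounded overlap, and $G(\cdot,\zeta)$ has a uniformly bounded integral along the geodesic. So the sum is $O(d_\Omega)$.

By \eqref{eq:degrees}, all but $O(d/n)$ of the non-regular charts therefore have a point in $[-\frac12,\frac12]$ where $|(f\circ\psi)'|\gtrsim\e^{-n/3}$. The second derivative of $f\circ\psi$ is bounded there. So the image of the core has length $\gtrsim\e^{-2n/3}$, and the chart is not flat. This proves (3).
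\end{proof}

\end{document}
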